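\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[teo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\im}{{\rm Im}}

\begin{document}

\title{On Levi-flat foliations of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

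\begin{abstract}
Elliptic fibrations of a K3 surface correspond to rational nef classes of square zero. We find the counterpart of this fact for irrational classes. We prove that a nef class of square zero either contains a single closed positive current, or is the class of a real analytic Levi-flat foliation whose compact leaves fill an open set of full measure. An explicit condition in the K3 lattice decides between the two cases, and no Diophantine hypothesis is involved. As a consequence, we classify the Levi-flat foliations with compact leaves on open subsets of K3 surfaces, and show that every K3 surface carries one of full measure.
\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface in a complex surface is \emph{Levi-flat} if it is foliated by complex curves. A foliation $\F$ of real codimension one is \emph{Levi-flat} if its leaves are. The complex curves contained in the leaves of $\F$ form its \emph{Levi foliation}. There are two basic examples: the pull-back of a real foliation by a holomorphic map to a Riemann surface, and the foliation defined by the real part of a closed holomorphic $1$-form. Fern\'andez-P\'erez, Mol and Rosas \cite{FMR} proved that, if meromorphic data are allowed, these two constructions account for all singular real analytic germs with holomorphic Levi foliation, and likewise for the real algebraic foliations of projective spaces.

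This leaves a global problem: which Levi-flat foliations exist on a given compact surface, and how far do they extend? In this article we solve it for foliations with compact leaves on K3 surfaces. For the first construction the answer is classical, since elliptic fibrations correspond to primitive integral nef classes of square zero. We show that the second construction is also governed by the lattice.

Let $X$ be a K3 surface, projective or not, and let $\Lambda=H^2(X,\Z)$. A \emph{parabolic class} is a non-zero nef class $\eta\in H^{1,1}(X,\R)$ with $\eta^2=0$. It is \emph{rigid} if it contains only one closed positive current. Its \emph{hull} $W_\eta$ is the smallest primitive sublattice of $\Lambda$ whose real span contains $\eta$, and its \emph{rank} is the rank of $W_\eta$. A sublattice is \emph{isotropic} if the intersection form vanishes identically on it; its rank is then at most three. If $W$ is primitive, isotropic and of rank three, then $W^\perp/W$ is one of the two even negative definite unimodular lattices of rank $16$, namely $E_8\oplus E_8$ and $D_{16}^+$. We say that $\eta$ is \emph{split} if
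\begin{itemize}
\item $W_\eta$ is isotropic of rank one or two, or
\item $W_\eta$ is isotropic of rank three and $W_\eta^\perp/W_\eta\simeq E_8\oplus E_8$.
\end{itemize}

A \emph{band} is an open set $V\subset X$ with a proper pluriharmonic submersion $s$ onto an open interval, having connected fibers. The fibers form a real analytic Levi-flat foliation, whose Levi foliation is defined by the closed holomorphic form $\partial s$. If $\chi\geq0$ is a non-zero test function, the form $\chi(s)\,ds\wedge d^cs$ is closed and semipositive on $X$. Its class is parabolic and, up to a positive factor, independent of $\chi$. We call it the \emph{class} of the band.

Koike and Uehara \cite{KU} built K3 surfaces containing a band with non-compact Levi leaves, by gluing two rational surfaces under a Diophantine condition. Lequen \cite{Leq} combined their examples with Verbitsky's ergodic theory of periods \cite{Ver} to obtain Levi-flat hypersurfaces in generic K3 surfaces. Our main result gives bands for every split class on every K3 surface, and shows that they leave almost nothing out:

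\begin{maintheorem}\label{teo-existence}
Let $\eta$ be a split parabolic class of rank $r\geq2$ on a K3 surface $X$. Then the union $U_\eta$ of the bands of class $\eta$ has full Lebesgue measure in $X$. Their foliations glue into a real analytic Levi-flat foliation $\F_\eta$ with compact leaves, and each Levi leaf is dense in a leaf of $\F_\eta$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item if $r=3$, then $U_\eta$ is a single band, diffeomorphic to $\T^3\times\R$, and the Levi leaves are biholomorphic to $\C$;
\item if $r=2$, then each component of $U_\eta$ is a band, the leaves of $\F_\eta$ are circle bundles over $\T^2$, and the Levi leaves are biholomorphic to $\C^*$.
\end{enumerate}
\end{maintheorem}

The proof is completed in Sect.~\ref{sec-full} and runs as follows. By changing the marking with isometries that respect $W_\eta$, we exhibit $X$ as an arbitrarily small deformation of a model surface (Sect.~\ref{sec-lattices}). This is the idea of \cite{Ver,Leq}, applied while keeping track of the class. The model is a Kummer surface if $r=3$ and a nearly degenerate elliptic surface if $r=2$; in both cases explicit bands carry almost all of its volume (Sect.~\ref{sec-models}). We then prove that these bands survive the deformation (Sect.~\ref{sec-persistence}). Since the periods of the perturbed $1$-form are imposed on us, the estimates must be free of small divisors. This is achieved by writing the equation for the leaves as a conservation law, which is solved by a leafwise Beurling transform. The closest precedent for this absence of arithmetic conditions is the recent theorem of Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} on the blow-up of $\Pe^2$ at nine points of a smooth cubic. We do not use that result.

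Rigid classes first appeared in dynamics \cite{Can}. Sibony, Soldatenkov and Verbitsky \cite{SSV} proved rigidity under strong irrationality assumptions, in particular when $\eta$ is orthogonal to no non-zero rational class; see also \cite{FT}. Koike \cite{Koi} attached a holomorphic foliation to any class of numerical dimension one having two smooth semipositive representatives. For K3 surfaces we obtain the complete answer:

\begin{maintheorem}\label{teo-rigid}
A parabolic class on a K3 surface is rigid if and only if it is not split. Every split class contains infinitely many smooth semipositive forms.
\end{maintheorem}

In particular, a parabolic class in $\NS(X)\otimes\R$ is rigid unless it is proportional to a rational class, since an isotropic sublattice of $\NS(X)$ has rank at most one. Note also that the two lattices $E_8\oplus E_8$ and $D_{16}^+$ lead to opposite behaviors. The proof, given in Sect.~\ref{sec-rigid}, combines the semicontinuity argument of \cite{SSV} with the non-divergence of unipotent orbits and, for $D_{16}^+$, with a second Kummer model.

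The two theorems yield a global version of the alternative of \cite{FMR}. Here the Levi foliation is not assumed to be holomorphic.

\begin{maintheorem}\label{teo-classification}
Let $\F$ be a $C^\infty$ Levi-flat foliation with compact leaves on a connected open subset $V$ of a K3 surface $X$. Then exactly one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item the Levi leaves are fibers of an elliptic fibration of $X$;
\item there is a split parabolic class $\eta$ of rank two or three such that $V\subset U_\eta$ and $\F$ is the restriction of $\F_\eta$.
\end{enumerate}
\end{maintheorem}

Thus a band with non-compact Levi leaves, however thin, is part of a foliation of full measure.

\begin{maincor}\label{cor-all}
Every K3 surface has an open subset of full measure that carries a real analytic Levi-flat foliation with compact leaves. The Levi leaves can be taken non-compact if and only if the Picard number is at most $19$.
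\end{maincor}

\section{Bands, classes and periods}\label{sec-prelim}

\subsection{Basic notation}

We write $x\cdot y$ for the intersection form on $\Lambda$, which is even, unimodular and of signature $(3,19)$. The holomorphic $2$-form and its class are both denoted by $\Omega=\Omega_1+i\Omega_2$. They are normalized by $\Omega_i\cdot\Omega_j=\delta_{ij}$. Volumes refer to the probability measure $\frac12\Omega\wedge\bar\Omega$, which is preserved by isomorphisms. A K\"ahler class $\kappa$ with $\kappa^2=1$ determines the Euclidean \emph{Hodge norm} on $\Lambda_\R$,
\begin{equation}\label{eq-norm}
\|x\|^2=2|x\cdot\Omega|^2+2(x\cdot\kappa)^2-x^2 .
\end{equation}

We use the following standard facts \cite{Huy}.
\begin{itemize}
\item The period map is surjective, and is a local isomorphism on the base of the Kuranishi family.
\item Every Hodge isometry $H^2(X,\Z)\to H^2(X',\Z)$ has the form $\pm F^*\circ w$, where $F:X'\to X$ is an isomorphism and $w$ belongs to the Weyl group of $X$.
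\item A class in the closed positive cone is nef if and only if it is non-negative on all $(-2)$-curves. If $\kappa$ is K\"ahler and $w$ is in the Weyl group, then $w\kappa-\kappa$ is a non-negative combination of $(-2)$-curves.
\item A primitive class of square zero in $\NS(X)$ is nef up to sign and the Weyl group. If it is nef, it is the fiber class of an elliptic fibration, possibly without sections.
\end{itemize}
By the Hodge index theorem, two orthogonal real $(1,1)$-classes of square zero are proportional.

\subsection{Levi-flat foliations with compact leaves}

Recall that a closed nowhere vanishing $1$-form on a compact connected manifold has dense leaves, unless its class is proportional to a rational one. The next lemma is essentially known; compare \cite{Bru,Koi}.

\begin{lem}\label{lem-band}
Let $V\subset X$ be open and let $\sigma$ be a proper $C^3$ submersion of $V$ onto an open interval, with connected Levi-flat fibers. Then the forms $\Theta_\chi=\chi(\sigma)\,d\sigma\wedge d^c\sigma$, for non-zero test functions $\chi\geq0$, are closed, and their classes are positive multiples of a parabolic class $\eta$.
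\begin{enumerate}[label=(\alph*)]
\item If $\eta$ has rank one, the Levi leaves are fibers of an elliptic fibration.
\item Otherwise, the Levi leaves are dense in the fibers of $\sigma$, and a reparametrization of $\sigma$ makes $V$ a band of class $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Levi-flatness means that $d\sigma\wedge d^c\sigma\wedge dd^c\sigma=0$. By Stokes' formula, $\int\chi(\sigma)(dd^c\sigma)^2=0$. In a frame whose first vector is tangent to the Levi leaves, the first diagonal entry of the Hermitian form $dd^c\sigma$ vanishes. Hence $(dd^c\sigma)^2\leq0$, with equality only where the off-diagonal entry vanishes too. It follows that
\[
dd^c\sigma=g\,d\sigma\wedge d^c\sigma
\]
for a $C^1$ function $g$. Thus $\Theta_\chi$ is closed, and $d^c\sigma$ restricts to a closed form on each fiber $M$. The forms $\Theta_\chi$ are semipositive and their products vanish, which gives the first assertion.

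In case (a), let $\pi:X\to\Pe^1$ be the fibration defined by $\eta$. The product of $\Theta_\chi$ with the pull-back of an area form is non-negative and has integral zero. So $\pi$ is constant on Levi leaves. The intersection of $M$ with a fiber of $\pi$ is then open and closed in that fiber, and (a) follows.

In case (b), letting $\chi$ tend to a Dirac mass, we see that the Gysin image of $[d^c\sigma|_M]$ is a non-zero multiple of $\eta$. Hence this class is not proportional to a rational one, and the Levi leaves are dense in $M$. Differentiating the displayed equation gives $dg\wedge d\sigma\wedge d^c\sigma=0$. Therefore $g$ is a function of $\sigma$, and $F(\sigma)$ is pluriharmonic if $F''+gF'=0$.
\end{proof}

\begin{lem}\label{lem-glue}
Let $\eta$ be a parabolic class of rank at least two. The foliations of the bands of class $\eta$ glue into a foliation $\F_\eta$ of their union $U_\eta$. Each component of $U_\eta$ is a band. Its Levi leaves are all biholomorphic to $\C$ or all biholomorphic to $\C^*$.
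\end{lem}

\begin{proof}
Let $M_1,M_2$ be leaves of two bands. Take forms $\Theta_1,\Theta_2$ as above, not vanishing along $M_1,M_2$ respectively. Since $\eta^2=0$, we have $\Theta_1\wedge\Theta_2=0$. So the two Levi foliations agree near $M_1\cap M_2$, and this compact set is saturated for both. By the density of the Levi leaves, it is empty or equal to both $M_1$ and $M_2$. This defines $\F_\eta$.

A component of $U_\eta$ fibers over a connected one-dimensional manifold. This is not a circle, because $X$ is simply connected. Near a common leaf, the pluriharmonic functions of two bands differ by an affine map. They can therefore be adjusted to a single function $s$ on the component.

The holomorphic vector field defined by $i_v\Omega=\partial s$ is tangent to the compact fibers of $s$, hence complete. Its orbits are the Levi leaves, which are thus copies of $\C$ or $\C^*$. Real vector fields on which $\partial s$ is constant preserve the Levi foliation. Their flows show that all Levi leaves in the component are diffeomorphic.
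\end{proof}

\subsection{Approximation}

Let $(X_0,\Omega_0)$ be a second K3 surface. We trivialize its Kuranishi family smoothly, so that nearby fibers are complex structures on the manifold $X_0$. We write $X_n\to X_0$ for a sequence of fibers tending to the central one.

\begin{lem}\label{lem-torelli}
Let $\eta$ be a parabolic class on $X$, and let $g_n:\Lambda\to H^2(X_0,\Z)$ be isometries with $g_n\Omega\to\Omega_0$. For large $n$ there are fibers $X_n\to X_0$, with holomorphic $2$-forms of class $g_n\Omega$ converging smoothly to $\Omega_0$, and isomorphisms $F_n:X_n\to X$ such that
\[
0\leq F_n^*\eta\cdot\kappa\leq|g_n\eta\cdot\kappa|
\]
for every K\"ahler class $\kappa$ of $X_n$. If $g_n\eta$ is nef on $X_n$, then $F_n^*\eta=g_n\eta$.
\end{lem}

\begin{proof}
The local Torelli theorem gives $X_n$, and then $g_n=\pm F_n^*\circ w_n$. For a K\"ahler class $\kappa$ of $X$ we have $w_n\eta\cdot\kappa=\eta\cdot w_n^{-1}\kappa\geq\eta\cdot\kappa$. This is the stated inequality. If $g_n\eta$ is nef, the sign is $+$ and $w_n\eta$ is nef. The opposite inequality then holds as well, so $w_n\eta=\eta$.
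\end{proof}

\section{Orbits of periods}\label{sec-lattices}

Fix a parabolic class $\eta$ on $X$ and put $W=W_\eta$. We now produce the isometries to which Lemma~\ref{lem-torelli} will be applied. For $y\in H^{1,1}(X,\R)\cap\eta^\perp$, define
\[
N_y(x)=(x\cdot\eta)\,y-(x\cdot y)\,\eta .
\]
These operators are skew and nilpotent, and they commute. The group $\mathcal U$ of their exponentials fixes $\Omega$ and $\eta$.

\subsection{Non-isotropic hulls}

We need the non-divergence theorem of Dani and Margulis, in the following form. \emph{There is $c>0$ such that, for every lattice $L\subset\Lambda_\R$ of covolume one, either some $uL$, with $u\in\mathcal U$, has no non-zero vector of norm less than $c$, or $L$ has a sublattice of covolume less than one whose span is $\mathcal U$-invariant.} This follows from \cite[Th.~5.2]{KM} applied to a large ball in $\mathcal U$. Indeed, only finitely many sublattices of $L$ have covolume less than one, and the covolume of a non-invariant one is unbounded under $\mathcal U$.

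\begin{prop}\label{prop-noniso}
If $W$ is not isotropic, there are $g_n\in{\rm O}(\Lambda)$ such that $g_n\Omega$ converges and $g_n\eta\to0$.
\end{prop}

\begin{proof}
We first check that every non-zero $\mathcal U$-invariant isotropic subspace $R$ contains $\eta$. Suppose that $\eta\notin R$, and let $x\in R$. From $N_y^2x=-(x\cdot\eta)\,y^2\,\eta$ we get $x\cdot\eta=0$. Then $N_yx=-(x\cdot y)\eta$ gives $x\cdot y=0$ for all $y$. So $x$ is in the span of $\Omega_1,\Omega_2,\eta$. As $x^2=0$, it is a multiple of $\eta$, whence $R=0$.

Fix a Hodge norm. Let $a_n$ be a real isometry of the intersection form with $a_n\Omega=\Omega$ and $a_n\eta=\eta/n$. Suppose that $a_n\Lambda$ has a sublattice of covolume less than one with invariant span. Its discriminant is an integer, bounded in absolute value by the square of the covolume, and hence is zero. Its radical spans a non-zero invariant isotropic subspace $R$. Then $a_n^{-1}R$ is rational and isotropic, and contains $\eta$. This contradicts the hypothesis.

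By Mahler's criterion, there are therefore $u_n\in\mathcal U$ and bases $\mathbf e_n$ of $\Lambda$ such that the bases $u_na_n\mathbf e_n$ are bounded. Along a subsequence they converge to a basis, and their integral Gram matrices are constant. Let $g_n\in{\rm O}(\Lambda)$ send $\mathbf e_n$ to the first basis of this subsequence. Then $k_n=u_na_ng_n^{-1}$ converges, while $g_n\Omega=k_n^{-1}\Omega$ and $g_n\eta=k_n^{-1}\eta/n$.
\end{proof}

\subsection{Isotropic hulls}

Suppose that $W$ is isotropic of rank $r\in\{2,3\}$. Since $\Lambda$ is even and unimodular, we can write
\[
\Lambda=(W\oplus W^*)\oplus E,\qquad E\simeq W^\perp/W,
\]
with $W^*$ isotropic and dual to $W$. In particular the pair $(\Lambda,W)$ is determined up to isometry by $E$. The group $\SL(W)$ acts on $\Lambda$, dually on $W^*$ and trivially on $E$.

Let $N$ be the group of real isometries acting trivially on $W$ and on $W^\perp/W$. Its elements are given by
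\[
x\mapsto x+Bx-\tfrac12B^*Bx+Cx\quad(x\in W_\R^*),\qquad x\mapsto x-B^*x\quad(x\in E_\R),
\]
where $B:W^*_\R\to E_\R$ is linear and $C:W_\R^*\to W_\R$ is skew. It is a nilpotent group with abelianization $(W\otimes E)_\R$, and $N_\Z=N\cap{\rm O}(\Lambda)$ is a cocompact lattice in it.

The kernel of $\Omega$ on $W_\R$ is an isotropic subspace of $H^{1,1}$, so it equals $\R\eta$. If $r=3$, let $\ell$ be the pair of independent covectors $(\ell_1,\ell_2)=(\Omega_1|_W,\Omega_2|_W)$. If $r=2$, multiply $\Omega$ by a constant of modulus one so that $\Omega_2\perp W$. Let then $\ell=\Omega_1|_W\neq0$, and let $v\in E_\R$ be the class of $\Omega_2$ modulo $W_\R$. In both cases $\eta$ is a fixed multiple of the vector product of the $r-1$ covectors in $\ell$.

\begin{lem}\label{lem-fiber}
The normalized periods with a given $\ell$, and with $\Omega_2\perp W$ and a given $v$ when $r=2$, form a single $N$-orbit.
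\end{lem}

\begin{proof}
Let $r=3$. A choice of $B$ removes the $E$-components, so that $\Omega_i=\ell_i+c_i$ with $c_i\in W_\R$ and $\ell_i\cdot c_j+\ell_j\cdot c_i=\delta_{ij}$. Two solutions $(c_1,c_2)$ differ by $(C\ell_1,C\ell_2)$ for some skew $C$.

Let $r=2$. A choice of $B$ gives $\Omega_1=\ell+c_1$ and $\Omega_2=v+c_2$, where $2\ell\cdot c_1=1$ and $\ell\cdot c_2=0$. Since $v^2=1$, the further choice $Bx=(x\cdot c_2)v$ removes $c_2$ and fixes $\Omega_1$. Finally, two possible values of $c_1$ differ by some $C\ell$.
\end{proof}

The proof also shows that there is a point $\Omega^\flat(\ell)$ in this orbit depending continuously on $\ell$.

We shall use a theorem of Dani and Raghavan \cite{DR}: \emph{if $r-1$ independent vectors of $\R^r$ span a hyperplane containing no non-zero rational vector, then the $\SL_r(\Z)$-orbit of this frame is dense in $(\R^r)^{r-1}$.} It applies to $\ell$, because $\ell$ spans the annihilator of $\eta$ in $W_\R^*$ and $W$ is the hull of $\eta$.

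\begin{prop}\label{prop-rank3}
Let $r=3$. Let $(X_0,\Omega_0)$ be any K3 surface, and $W_0\subset H^2(X_0,\Z)$ a primitive isotropic lattice of rank three with $W_0^\perp/W_0\simeq W^\perp/W$. Then there are isometries $g_n:\Lambda\to H^2(X_0,\Z)$ such that $g_nW=W_0$, $g_n\Omega\to\Omega_0$, and $g_n\eta$ tends to a generator of the line $(W_0)_\R\cap H^{1,1}(X_0,\R)$.
\end{prop}

\begin{proof}
Identify the two pairs of lattices. As $\Omega$ maps $W_\R$ onto $\C$, the space $W_\R^\perp\cap H^{1,1}(X,\R)$ projects onto $E_\R$. For $y$ in this space, $\exp(tN_y)$ is a one-parameter subgroup of $N$ fixing $\Omega$. Its direction in the abelianization is $\eta\otimes\bar y$, where $\bar y$ is the image of $y$ in $E_\R$. The coordinates of $\eta$ in $W$ are independent over $\Q$, so the same holds for those of $\eta\otimes\bar y$ when $y$ is generic.

A nilflow is minimal if the induced flow on the abelianized torus is minimal \cite{AGH}. Hence $N_\Z\exp(\R N_y)$ is dense in $N$, and $N_\Z\Omega$ is dense in $N\Omega$. The same applies to $h\Omega$ for every $h\in\SL(W)$.

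Write $\Omega_0=u\,\Omega^\flat(\ell_0)$ with $u\in N$, and choose $h_k\in\SL(W)$ with $h_k\ell\to\ell_0$. The points $u\,\Omega^\flat(h_k\ell)$ lie in the closure of $N_\Z\,\SL(W)\,\Omega$ and tend to $\Omega_0$. This gives $g_n$. The convergence of $g_n\eta$ follows from its expression as a vector product.
\end{proof}

\begin{prop}\label{prop-rank2}
Let $r=2$ and let $f,\gamma$ be a basis of $W$. For every $\varepsilon>0$ there are $g_n\in{\rm O}(\Lambda)$, preserving $W$, such that $g_n\eta$ tends to a non-zero multiple of $f$ and $g_n\Omega$ tends to a period $\Omega^\varepsilon$ with
\begin{equation}\label{eq-model}
\Omega^\varepsilon\cdot f=0,\qquad\Omega^\varepsilon\cdot\gamma=\varepsilon,\qquad\im\,\Omega^\varepsilon\equiv v\ \bmod W_\R .
\end{equation}
\end{prop}

\begin{proof}
Choose $h_n\in\SL(W)$ such that $h_n\ell$ tends to the covector with values $0,\varepsilon$ on $f,\gamma$. By Lemma~\ref{lem-fiber} and the cocompactness of $N_\Z$, there are $u_n\in N_\Z$ such that $u_nh_n\Omega$ is bounded. Take $g_n=u_nh_n$ along a convergent subsequence.
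\end{proof}

\section{Persistence of Levi-flat foliations}\label{sec-persistence}

We consider pairs $(M,\HH)$, formed by a compact $3$-manifold and a space of closed real $1$-forms, of one of two kinds:
\begin{itemize}
\item $M=\T^3$, and $\HH$ consists of the constant forms;
\item $M$ is a principal circle bundle over $\T^2$, and $\HH$ consists of the pull-backs of constant forms.
\end{itemize}
A \emph{collar} in $(X_0,\Omega_0)$ is a smoothly embedded $M\times I$, where $I$ is a compact interval with coordinate $\sigma$, on which
\begin{equation}\label{eq-collar}
\Omega_0=(d\sigma+i\theta_0)\wedge\omega,\qquad\theta\wedge d_M\omega=0\quad\text{for all }\theta\in\HH .
\end{equation}
Here $\theta_0\in\HH$, and $\omega$ is a complex $1$-form on $M$ depending smoothly on $\sigma$. Note that $d\sigma+i\theta_0$ is holomorphic, and that $\theta_0\wedge\omega\wedge\bar\omega$ vanishes nowhere.

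For $\theta\in\HH$, let $j(\theta)\in H^2(X_0,\R)$ be the class of $\chi(\sigma)\,d\sigma\wedge\theta$, where $\chi\geq0$ is a test function on the interior of $I$ with integral one. The map $j$ is defined over $\Q$. We call $\theta$ \emph{irrational} if its class is not proportional to a rational one. We write $H^k$ for the $L^2$ Sobolev spaces on $M\times I$.

\begin{lem}\label{lem-linear}
For every irrational $\theta\in\HH$ close to $\theta_0$ there is a linear operator $P_\theta$, from $1$-forms along $M$ of class $H^6$ to functions of class $H^6$, such that
\[
\theta\wedge d_M\big((P_\theta\xi)\,\omega+\xi\big)=0 .
\]
Its norm is bounded independently of $\theta$.
\end{lem}

\begin{proof}
Let $\G$ be the foliation $d\sigma=\theta=0$ of $M\times I$. Let $Z,\bar Z$ be the complex vector fields tangent to $\G$ and dual to $\omega,\bar\omega$. By \eqref{eq-collar}, $\omega$ is closed along $\G$. Therefore $Z$ and $\bar Z$ commute and preserve the volume $|d\sigma\wedge\theta\wedge\omega\wedge\bar\omega|$, which we use to define $L^2$. Integration by parts gives
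\[
\|Zu\|_{L^2}=\|\bar Zu\|_{L^2}
\]
for smooth $u$. Let $\EE$ be the $L^2$ closure of the space of differentials along $\G$ of smooth functions. Then
\begin{equation}\label{eq-beurling}
\|\xi(Z)\|_{L^2}=\|\xi(\bar Z)\|_{L^2}\qquad\text{for }\xi\in\EE .
\end{equation}

So $\xi\mapsto\xi(\bar Z)$ is injective on $\EE$ and has closed range. A function $h$ orthogonal to the range satisfies $Zh=0$. After mollifying along the action of $\R^2$ generated by the real and imaginary parts of $Z$, the same integration by parts gives $\bar Zh=0$. Thus, on almost every slice, $h$ is a function of a primitive of $\theta$, invariant under its dense group of periods. Hence $h$ depends only on $\sigma$, and the range consists of the functions with mean zero on the slices.

We claim that, if $\xi\in\EE$ and $q=\xi(\bar Z)\in H^k$, then
\begin{equation}\label{eq-sobolev}
\|\xi\|_{H^k}\leq C_k\|q\|_{H^k}.
\end{equation}
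For $k=0$ this is \eqref{eq-beurling}. Consider the frame formed by the real and imaginary parts of $Z$, by $\partial_\sigma$, and by a vector field on $M$ on which $\theta$ equals $1$. The flow of each field $D$ of this frame preserves $\G$. So the difference quotients of $\xi$ along this flow belong to $\EE$; for $D=\partial_\sigma$ we work over interior subintervals of $I$. If $q\in H^1$, their values on $\bar Z$ are bounded in $L^2$. By \eqref{eq-beurling}, the Lie derivative $L_D\xi$ exists and belongs to $\EE$. It satisfies
\[
(L_D\xi)(\bar Z)=Dq-\xi([D,\bar Z]),
\]
where $[D,\bar Z]$ is tangent to $\G$. Now \eqref{eq-sobolev} follows by induction on $k$. The constant $C_k$ depends only on finitely many derivatives of the frame, so it is uniform for $\theta$ near $\theta_0$.

Given any $\xi$ of class $H^6$, let $m(\sigma)$ be the mean of $\xi(\bar Z)$ on the slices. Let $\xi'\in\EE$ satisfy $\xi'(\bar Z)=\xi(\bar Z)-m$, and put $P_\theta\xi=\xi'(Z)-\xi(Z)$. Along $\G$ we have $(P_\theta\xi)\omega+\xi=\xi'+m\bar\omega$, and this form is closed along $\G$.
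\end{proof}

\begin{prop}\label{prop-persistence}
Let $M\times I$ be a collar in $X_0$. Let $X_n\to X_0$, with holomorphic $2$-forms $\Omega^{(n)}\to\Omega_0$. Let $\theta_n\in\HH$ be irrational forms such that $\theta_n\to\theta_0$ and $j(\theta_n)\cdot\Omega^{(n)}=0$. Then, for large $n$, there are embeddings $\varphi_n:M\times I\to X_n$, converging in $C^3$ to the inclusion, which send the leaves of $d\sigma=\theta_n=0$ to complex curves. The class $j(\theta_n)$ is nef on $X_n$.
\end{prop}

\begin{proof}
A real tangent $2$-plane is a complex line if and only if the holomorphic $2$-form vanishes on it. We must therefore solve $\theta_n\wedge\varphi_n^*\Omega^{(n)}=0$ on each slice $M_\sigma=M\times\{\sigma\}$.

\smallskip\noindent\underline{Step 1.} \emph{The error is leafwise exact.}
Let $\HH'=\HH\otimes\C$ for the first kind of pair. For the second kind, let $\HH'$ be the complex span of $\HH$ and a connection form. If $\theta\in\HH\setminus\{0\}$ and $\lambda\in\HH'$, then $\theta\wedge\lambda$ is closed. The classes of these forms fill the annihilator of $\theta$ in $H^2(M,\C)$. This is clear on $\T^3$. On a non-trivial circle bundle the annihilator is a line, and the product of $\theta$ with the connection form spans it.

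The form $\Omega^{(n)}|_{M_\sigma}-i\theta_n\wedge\omega$ is closed and tends to zero. By hypothesis, its class annihilates $\theta_n$. The maps $\lambda\mapsto[\theta\wedge\lambda]$ have constant rank, so they have locally bounded right inverses. Using also the Green operator of $M$, we obtain
\begin{equation}\label{eq-error}
\Omega^{(n)}|_{M_\sigma}=\theta_n\wedge(i\omega+\lambda_n)+d_M\beta_n,
\end{equation}
where $\lambda_n$ and $\beta_n$ tend to zero in $C^\infty(M\times I)$.

\smallskip\noindent\underline{Step 2.} \emph{Transverse holomorphic discs.}
Take a real analytic Riemannian metric on the total space of the Kuranishi family, and the exponential maps of the fibers. In a holomorphic chart, expand $\exp_x(w)$ in powers of $w$ and $\bar w$, and keep the terms free of $\bar w$. The result is independent of the chart and holomorphic in $w$, and its derivative at $w=0$ is the identity. Evaluating it at $w=p\,\partial_\sigma$, we get maps
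\[
\Phi_n:(M\times I)\times\{|p|<r_0\}\to X_n .
\]
They are holomorphic in $p$, converge smoothly as $n\to\infty$, and satisfy $\Phi_n(x,0)=x$.

On $M_\sigma\times\{|p|<r_0\}$, the form $\Phi_n^*\Omega^{(n)}$ does not involve $d\bar p$. Write it as $\Psi_p+dp\wedge\mu_p$, where $\Psi_p$ and $\mu_p$ are forms on $M$. Since it is closed, both are holomorphic in $p$, and $\partial_p\Psi_p=d_M\mu_p$. Hence
\[
\Phi_n^*\Omega^{(n)}=\Omega^{(n)}|_{M_\sigma}+db_n,\qquad b_n=\int_0^p\mu_z\,dz .
\]
The $1$-form $b_n$ involves neither $dp$ nor $d\bar p$. Moreover, $\mu_0$ is the contraction of $\Omega^{(n)}$ with $\partial_\sigma$, which tends to $\omega$. Therefore
\[
b_n=p\,\omega+R_n(p),\qquad R_n(p)=\sum_{k\geq1}R_{n,k}\,p^k ,
\]
where $R_{n,1}\to0$ in $C^6$ and, by Cauchy's estimates, $\|R_{n,k}\|_{C^6}\leq C(2/r_0)^k$.

\smallskip\noindent\underline{Step 3.} \emph{The fixed point.}
For a small function $p$ on $M\times I$, let $\varphi(x)=\Phi_n(x,p(x))$. By \eqref{eq-error}, on each slice we have
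\[
\theta_n\wedge\varphi^*\Omega^{(n)}=\theta_n\wedge d_M\big(p\,\omega+\beta_n+R_n(p)\big).
\]
It suffices to solve
\[
p=P_{\theta_n}\big(\beta_n+R_n(p)\big).
\]
The right-hand side contains no derivative of $p$, and $H^6$ is a Banach algebra. By Lemma~\ref{lem-linear}, for large $n$ it is a contraction of a small ball of $H^6$, with radius and contraction factor independent of $n$. The fixed point $p_n$ satisfies $\|p_n\|_{H^6}\leq C\|\beta_n\|_{H^6}$. Since $H^6\subset C^3$ in dimension four, this gives $\varphi_n$.

Finally, the image of $\chi(\sigma)\,d\sigma\wedge\theta_n$ under $\varphi_n$ is a closed form of class $j(\theta_n)$. Its kernel is a complex line wherever it is non-zero, so it has type $(1,1)$. It is semipositive, because $d\sigma\wedge\theta_0$ is semipositive and nowhere zero on the collar.
\end{proof}

\section{Kummer surfaces and elliptic surfaces}\label{sec-models}

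Let $Y=\R^4/\Z^4$ be a complex torus, with real coordinates $x_1,\dots,x_4$, and let $K$ be its Kummer surface. The blow-up of $Y$ at the $16$ points of order at most two is a double cover of $K$. By comparing pull-backs to it, we view $H^2(Y,\Q)$ as a subspace of $H^2(K,\Q)$.

\begin{example}\label{ex-split}
The slab $\{0<x_1<1/2\}$ embeds in $K$ as a set of full measure. Let $dx_1+i\theta_0$ be the holomorphic $1$-form with real part $dx_1$. Write the slab as $\T^3\times(0,1/2)$, with $\sigma=x_1$ and with $\partial_\sigma$ a constant field in the kernel of $\theta_0$. Compact subintervals then give collars of the first kind, of volume arbitrarily close to one.

The class $j(\theta)$ is a fixed non-zero multiple of $dx_1\wedge\theta$. So $j$ maps $\HH$ isomorphically onto the real span of a primitive isotropic lattice $W_0$ of rank three. We claim that $W_0^\perp/W_0\simeq E_8\oplus E_8$. The torus $\{x_1=1/4\}$ cuts $K$ into two pieces. By Mayer--Vietoris, $W_0^\perp$ is the sum of the images of their second integral homology groups. These images are orthogonal, and each contains eight exceptional curves. Thus the definite lattice $W_0^\perp/W_0$ is decomposable, whereas $D_{16}^+$ is not.
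\end{example}

\begin{example}\label{ex-rigid}
Let $c_1,c_2,c_3$ be real numbers independent over $\Q$, and put
\[
\Theta=c_1\,dx_2\wedge dx_3+c_2\,dx_3\wedge dx_1+c_3\,dx_1\wedge dx_2 .
\]
The kernel of $\Theta$ is spanned by $(c_1,c_2,c_3,0)$ and $(0,0,0,1)$, and is dense in $Y$. Choose the complex structure so that $\Theta=i\,dz\wedge d\bar z$ for a complex linear function $z$. Then $\Theta$ defines a parabolic class $\eta_1$ on $K$, whose hull is isotropic of rank three.

This class is rigid. Indeed, a closed positive current $T$ on $Y$ cohomologous to $\Theta$ satisfies $T\wedge\Theta=0$, so it is a measure times $\Theta$. Closedness makes this measure invariant under translations along $\ker\Theta$, whence $T=\Theta$. Therefore any two positive currents in $\eta_1$ agree off the exceptional curves. A potential for their difference lifts to a pluriharmonic function on $Y$ minus $16$ points, and so it is constant.
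\end{example}

For classes of rank two, the vector $v$ is a continuous invariant, and one model is not enough. Keep the notation of Proposition~\ref{prop-rank2}. Let $X^\varepsilon$ be a marked K3 surface with period $\Omega^\varepsilon$. After changing the marking by a sign and an element of the Weyl group, $f$ is the fiber class of an elliptic fibration. As $\varepsilon\to0$, these fibrations degenerate. Such degenerations are studied in \cite{OO,ABE}; we prove directly what is needed.

\begin{prop}\label{prop-elliptic}
For every $\delta>0$, some $X^\varepsilon$ contains finitely many disjoint collars of the second kind, of total volume greater than $1-\delta$. For each of them, $j(\theta_0)=2\pi f$ and $j(\HH)=W_\R$.
\end{prop}

\begin{proof}
We work along a sequence $\varepsilon=\varepsilon_k\to0$ and pass freely to subsequences.

\smallskip\noindent\underline{Step 1.} \emph{There is $c>0$ such that, for $\varepsilon<1$,}
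\begin{equation}\label{eq-short}
x\in\Lambda,\quad x\cdot f=x^2=0,\quad|x\cdot\Omega^\varepsilon|<c\quad\Longrightarrow\quad x\in W .
\end{equation}
The lattice $f^\perp/\Z f$ has signature $(2,18)$. On it, $2|x\cdot\Omega^\varepsilon|^2-x^2$ is the square of a Euclidean norm that dominates the intersection form. Hence $|x\cdot\gamma|\leq2c\varepsilon$, and $x\in W^\perp$ if $c<1/2$. The image $\bar x$ of $x$ in $E$ satisfies $\bar x^2=0$ and $|\bar x\cdot v|<c$. As $E$ has signature $(1,17)$, the form $2(\bar x\cdot v)^2-\bar x^2$ is positive definite. So $\bar x=0$ if $c$ is small in terms of $v$.

\smallskip\noindent\underline{Step 2.} \emph{The limit of the Weierstrass equations.}
An elliptic K3 surface has no multiple fibers. It is obtained from its Jacobian fibration by regluing with flows of vertical holomorphic vector fields \cite[Ch.~I, \S1.5]{FM}. The two are thus locally isomorphic over the base, compatibly with the $2$-forms. Their lattices are identified in such a way that the fiber classes agree and the periods agree modulo $\C f$.

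The Jacobian of $X^{\varepsilon_k}$ has an equation
\[
y^2=x^3+A_k(t)x+B_k(t),
\]
where $A_k,B_k$ are binary forms of degrees $8,12$ and $\Delta_k=4A_k^3+27B_k^2\not\equiv0$. The equation is \emph{minimal}: at no point do we have both $\ord A_k\geq4$ and $\ord B_k\geq6$. The form $\Omega^{\varepsilon_k}$ is a constant multiple of $dt\wedge dx/y$. Let $\mathcal V_k$ be the volume of the latter form. Its density on the base is the area of the fiber. By homogeneity and the logarithmic growth of periods near a nodal cubic, this density is comparable, with absolute constants, to
\begin{equation}\label{eq-density}
Q_k^{-1/6}\Big(1+\log^+\frac{Q_k}{|\Delta_k|}\Big),\qquad Q_k=|A_k|^3+|B_k|^2 .
\end{equation}

Define the size of $(A,B)$ as $\|A\|^3+\|B\|^2$, using ${\rm SU}(2)$-invariant Hermitian norms. By minimality and the Hilbert--Mumford criterion, the size has a positive infimum on the $\SL_2(\C)$-orbit of $(A_k,B_k)$. Using this group and the scalings $(u^4A,u^6B)$, we may assume that $(A_k,B_k)\to(A,B)$, where $(A,B)$ has size one and minimizes the size in its orbit. We claim that $(A,B)$ is not a minimal equation. Suppose that it is.

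If $4A^3+27B^2\not\equiv0$, the limit is a K3 surface with rational double points. By simultaneous resolution, the normalized periods on $f^\perp/\Z f$ converge for suitable markings, and so do the norms of Step~1. But the non-zero vector $\gamma$ has norm $\sqrt2\,\varepsilon_k\to0$, a contradiction.

If $4A^3+27B^2\equiv0$, then $(A,B)=(-3G^2,2G^3)$ for a quartic $G$ with simple roots, and $\mathcal V_k\to\infty$ by \eqref{eq-density}. Take two simple loops, each surrounding two roots of $G$, on which the periods of $dt/\sqrt G$ are independent over $\R$. Choose them to avoid the limits of the roots of $\Delta_k$. Over each loop, the vanishing cycle of the nearly nodal fibers sweeps out a torus, whose class is orthogonal to $f$ and has square zero. The periods of $dt\wedge dx/y$ on the two tori converge to a non-zero constant times those of $dt/\sqrt G$. By \eqref{eq-short}, both classes lie in $W$ for large $k$. Their periods are then dependent over $\R$, by \eqref{eq-model}. This is again a contradiction.

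Hence $\ord A\geq4$ and $\ord B\geq6$ at some point, which we move to $t=0$ by ${\rm SU}(2)$. The diagonal subgroup decreases the size unless
\[
(A,B)=(at^4,bt^6),\qquad(a,b)\neq(0,0).
\]
So this is the limit.

\smallskip\noindent\underline{Step 3.} \emph{The volume concentrates on a long annulus.}
Put $a_k=t^{-4}A_k$, $b_k=t^{-6}B_k$ and $d_k=4a_k^3+27b_k^2$. Over $\C^*$ the equation becomes $y^2=x^3+a_kx+b_k$, and the $2$-form becomes $(dt/t)\wedge dx/y$. If $a\neq0$, we may assume that the coefficients of $t$ and $t^{-1}$ in $a_k$ vanish. This follows from the implicit function theorem, applied to the two unipotent subgroups of $\SL_2(\C)$. If $a=0$, we arrange the same for $b_k$.

Let $\rho_k^+$ be the value of $\log|t|$ at which the largest monomial of positive degree in $a_k$ and $b_k$ has modulus one. Define $\rho_k^-$ in the same way, using the monomials of negative degree. These numbers exist by minimality, and $\rho_k^\pm\to\pm\infty$. Fix a small ball $\mathcal B$ around $(a,b)$. For a suitable constant $C_0$ and large $k$, we have $(a_k(t),b_k(t))\in\mathcal B$ whenever $\log|t|$ belongs to
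\[
I_k=[\rho_k^-+C_0,\ \rho_k^+-C_0].
\]
Choose $C_1$ such that $C_1-\log|4a'^3+27b'^2|\geq1$ for $(a',b')\in\mathcal B$. The function
\[
h_k(\rho)=C_1-\frac1{2\pi}\int_0^{2\pi}\log|d_k(e^{\rho+i\phi})|\,d\phi
\]
is concave, and at least $1$ on $I_k$. Let $m_k$ be its maximum on $I_k$. By \eqref{eq-density}, the volume over a subinterval of $I_k$ is comparable to the integral of $h_k$ on it. By concavity,
\begin{equation}\label{eq-volume}
\mathcal V_k\geq c'\,|I_k|\,m_k
\end{equation}
for some $c'>0$.

We show that the volume over $\{\log|t|\geq\rho_k^+-C_0\}$ is $O(m_k)$; the other end is treated in the same way. Replace $t$ by $e^{\rho_k^+}t$. Then $a_k,b_k$ converge to polynomials $a^+,b^+$ of degrees at most $4,6$. They have constant terms $a,b$ and are not both constant. The last property means that the limit equation is minimal at infinity. It is also minimal at each $t_0\in\C^*$. Otherwise we would have $a^+=a(1-t/t_0)^4$ and $b^+=b(1-t/t_0)^6$, contrary to the vanishing of a linear coefficient.

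Thus, near each point of the closed disc $\{|t|\geq e^{-C_0}\}\cup\{\infty\}$, either the rescaled $A_k$ tends to a function vanishing to order at most $3$, or the rescaled $B_k$ tends to one vanishing to order at most $5$. Since $Q_k^{-1/6}\leq\min(|A_k|^{-1/2},|B_k|^{-1/3})$, the first factor in \eqref{eq-density} is bounded in $L^{11/10}$. Next, the logarithm of the modulus of a polynomial of bounded degree, minus its mean on a fixed circle, is locally bounded in every $L^q$ with $q<\infty$. So the second factor is $O(m_k)$ in $L^{11}$. H\"older's inequality gives the desired bound.

By \eqref{eq-volume}, the fraction of the volume lying over $I_k$ tends to one. This remains true if we remove intervals of length two from both ends of $I_k$.

\smallskip\noindent\underline{Step 4.} \emph{The collars.}
The smooth cubics parametrized by $\mathcal B$ carry a primitive cycle invariant under monodromy. We take any primitive cycle if $4a^3+27b^2\neq0$, and the vanishing cycle otherwise. The period $\varpi$ of $dx/y$ on this cycle is holomorphic and non-zero on $\mathcal B$. Let $\varpi_k(t)=\varpi(a_k(t),b_k(t))$, and let $c_k$ be its constant Laurent coefficient. If $\mathcal B$ is small, the $c_k$ are bounded and non-zero, and $|\varpi_k/c_k-1|\leq1/4$. Hence
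\[
\frac{\varpi_k}{c_k}\,\frac{dt}t=\frac{dt'}{t'},\qquad t'=te^{g(t)},\quad|g|<1,
\]
and $t'$ is a coordinate on the annulus. Put $\sigma=\log|t'|$ and $\theta_0=d\arg t'$. Shrink $I_k$ by one at each end, and remove small neighborhoods of the values of $\sigma$ at the singular fibers. By Step~3, for large $k$ we are left with finitely many compact intervals $I$ such that the regions $\{\sigma\in I\}\subset X^{\varepsilon_k}$ have total volume greater than $1-\delta$.

On each region, translation along the invariant cycle is a free circle action preserving the $2$-form. The quotient is an oriented circle bundle over an annulus. We identify it with $\T^2\times I$, taking $\arg t'$ as a coordinate of $\T^2$. The region becomes $M\times I$, with $M$ a principal circle bundle over $\T^2$, and $\Omega^{\varepsilon_k}=(d\sigma+i\theta_0)\wedge\omega$ for a unique $\omega$ without $d\sigma$ component. The contraction of the $2$-form with the generator of the action is a constant multiple of $\varpi_k\,dt/t$, hence of $d\sigma+i\theta_0$. So $\omega$ is invariant and is constant on the generator. Therefore $d_M\omega$ comes from $\T^2$, and \eqref{eq-collar} holds.

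Clearly $j(\theta_0)=2\pi f$. The space $j(\HH)$ is spanned by $f$ and by the class $x$ of a torus swept out by the invariant cycle over a circle $|t'|={\rm const}$. We have $x\cdot f=x^2=0$, and the period of $(dt/t)\wedge dx/y$ on this torus is $\pm2\pi ic_k$. Since $\mathcal V_k\to\infty$, \eqref{eq-short} gives $x\in W$. As $c_k\neq0$, the classes $x$ and $f$ are independent.
\end{proof}

\section{Levi-flat foliations of full measure}\label{sec-full}

\noindent\emph{Proof of Theorem \ref{teo-existence}.}
Fix $\delta>0$. If $r=3$, let $X_0$ and $W_0$ be as in Example~\ref{ex-split}, choose one collar of volume greater than $1-\delta$, and take $g_n$ from Proposition~\ref{prop-rank3}. If $r=2$, let $X_0=X^\varepsilon$ and its collars be as in Proposition~\ref{prop-elliptic}, put $W_0=W$, and take $g_n$ from Proposition~\ref{prop-rank2}.

In both cases $g_n\Omega\to\Omega_0$ and $g_nW=W_0$. For each collar, $j$ is an isomorphism of $\HH$ onto $(W_0)_\R$. The class $j(\theta_0)$ is the same for all collars, and $g_n\eta$ tends to a non-zero multiple of it. Replacing $(g_n,\Omega)$ by $(-g_n,-\Omega)$ if necessary, and rescaling $\eta$, we may assume that $g_n\eta\to j(\theta_0)$.

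Let $X_n$ and $F_n$ be given by Lemma~\ref{lem-torelli}, and put $\theta_n=j^{-1}(g_n\eta)$. These forms are irrational, because $r\geq2$. They tend to $\theta_0$ and satisfy $j(\theta_n)\cdot g_n\Omega=\eta\cdot\Omega=0$. Proposition~\ref{prop-persistence} therefore applies to each collar. In particular $g_n\eta$ is nef on $X_n$, so that $F_n^*\eta=g_n\eta$.

The function $\sigma\circ\varphi_n^{-1}$ satisfies the hypotheses of Lemma~\ref{lem-band} on the interior of $\varphi_n(M\times I)$. The forms $\Theta_\chi$ of that lemma have zero product with the image of $\chi(\sigma)\,d\sigma\wedge\theta_n$. Their classes are thus proportional to $g_n\eta$, and the interior is a band of this class. Applying $F_n$, for large $n$ we obtain bands of class $\eta$ in $X$ of total volume greater than $1-\delta$. As $\delta$ is arbitrary, $U_\eta$ has full measure.

Lemmas~\ref{lem-band} and~\ref{lem-glue} give the foliation $\F_\eta$ and the density of the Levi leaves. Every component of $U_\eta$ has positive volume, so for small $\delta$ it contains one of the bands just constructed. Its leaves are therefore diffeomorphic to the corresponding $M$, and its Levi leaves to the leaves of $\theta_n$. If $r=3$, the periods of $\theta_n$ are independent over $\Q$ and these leaves are planes. If $r=2$, they are cylinders. Finally, if $r=3$ we used a single collar for each $\delta$. So one component of $U_\eta$ has volume one, and there is no other.
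\qed

\section{Rigid classes and the classification}\label{sec-rigid}

The following semicontinuity argument is adapted from \cite{SSV}.

\begin{prop}\label{prop-semicont}
Let $\eta$ be a parabolic class on $X$. Suppose that $g_n:\Lambda\to H^2(X_0,\Z)$ are isometries with $g_n\Omega\to\Omega_0$ and $g_n\eta\to\pm\eta_0$, where $\eta_0$ is zero or a rigid parabolic class on $X_0$. Then $\eta$ is rigid.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem-torelli} and put $\eta_n=F_n^*\eta$. Every K\"ahler form of $X_0$ is a smooth limit of K\"ahler forms of $X_n$. By the lemma and \eqref{eq-norm}, the classes $\eta_n$ are bounded. A limit $\eta'$ is a $(1,1)$-class of square zero, and
\[
0\leq\eta'\cdot\kappa\leq\eta_0\cdot\kappa
\]
for every K\"ahler class $\kappa$ of $X_0$, hence for every nef class. If $\eta_0=0$, then $\eta'=0$. Otherwise, taking $\kappa=\eta_0$ shows that $\eta'$ is a non-negative multiple of $\eta_0$. In both cases $\eta'$ contains only one closed positive current.

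Let $T,T'$ be closed positive currents in $\eta$, and write $T-T'=dd^cu$ with $u$ of mean zero. The functions $u_n=u\circ F_n$ have mean zero and the same $L^1$ norm as $u$, for the volume of $X_n$. The currents $F_n^*T$ and $F_n^*T'$ have bounded mass. So the Laplacians of the $u_n$, for a convergent sequence of K\"ahler metrics, are measures of bounded mass. By the gradient estimate for Green's function, $u_n$ is bounded in $W^{1,1}$.

Along a subsequence, $u_n\to u_\infty$ in $L^1$, and the two currents converge to closed positive currents in $\eta'$. These limits coincide. Hence $u_\infty$ is pluriharmonic with mean zero, that is, $u_\infty=0$. Therefore $u=0$ and $T=T'$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{teo-rigid}.}
A split class is the class of a band. In rank at least two this is Theorem~\ref{teo-existence}. In rank one, we take the preimage under the elliptic fibration of a round annulus free of critical values. The forms $\chi(s)\,ds\wedge d^cs$, suitably normalized, are then infinitely many smooth semipositive representatives.

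Suppose that $\eta$ is not split. If $W_\eta$ is not isotropic, take $g_n$ from Proposition~\ref{prop-noniso}. The limit of $g_n\Omega$ is the period of a K3 surface, and Proposition~\ref{prop-semicont} applies with $\eta_0=0$.

There remains the case $W_\eta^\perp/W_\eta\simeq D_{16}^+$. The class $\eta_1$ of Example~\ref{ex-rigid} is rigid, so it is not split, by the first paragraph. Its hull $W_1$ therefore satisfies $W_1^\perp/W_1\simeq D_{16}^+$. By Proposition~\ref{prop-rank3}, there are isometries $g_n$ such that $g_n\Omega$ tends to the period of this Kummer surface and $g_n\eta$ tends to a multiple of $\eta_1$. Proposition~\ref{prop-semicont} shows that $\eta$ is rigid.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{teo-classification}.}
The leaves of $\F$ are two-sided, because $X$ is simply connected. They have trivial holonomy, because all leaves are compact. By Reeb stability, near each leaf $\F$ is given by a proper submersion, and Lemma~\ref{lem-band} applies. The ray $\R_+\eta$ that it provides is locally constant on $V$, hence constant. The class $\eta$ contains distinct semipositive forms, so it is split by Theorem~\ref{teo-rigid}. If its rank is one, we are in case (a). Otherwise $V$ is covered by bands of class $\eta$ whose leaves are those of $\F$, and we are in case (b). The Levi leaves are compact in the first case and non-compact in the second.
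\qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor-all}.}
The lattice $\Lambda$ is the sum of three hyperbolic planes and $E_8\oplus E_8$. So it contains a primitive isotropic $W$ of rank three with $W^\perp/W\simeq E_8\oplus E_8$. Let $\eta\in W_\R$ be the vector product of $\Omega_1|_W$ and $\Omega_2|_W$, with the sign that puts it in the closed positive cone. It generates the line $W_\R\cap H^{1,1}(X,\R)$.

Fix a K\"ahler class $\kappa$ with $\kappa^2=1$. Up to sign, $\eta\cdot\kappa$ is the determinant of $(\Omega_1,\Omega_2,\kappa)$ on a basis of $W$. By \eqref{eq-norm}, the covolume of $W$ equals $2^{3/2}\,\eta\cdot\kappa$. The same holds for $wW$ and $w\eta$, for $w$ in the Weyl group. Only finitely many sublattices have covolume below a given bound, so some $w$ minimizes $w\eta\cdot\kappa$. If $w\eta$ were negative on a $(-2)$-curve, the reflection in that curve would lower this number. Hence $w\eta$ is nef. It is split, since its hull is contained in $wW$. If its rank is at least two, we apply Theorem~\ref{teo-existence}. If its rank is one, we take the levels of $\log|\pi|$, where $\pi:X\to\Pe^1$ is the elliptic fibration, and discard the finitely many critical ones.

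The rank of $w\eta$ is at least two if $W\cap\NS(X)=0$. Suppose that the Picard number is at most $19$. In the $20$-dimensional quadric of $\Pe(\Lambda_\C)$, the subspace $\Pe(\NS(X)_\C)$ cuts out a set of dimension at most $17$. By Kleiman's transversality theorem, a general translate of the plane $\Pe(W_\C)$ under ${\rm SO}(\Lambda_\C)$ avoids this set. By Borel's density theorem, such a translate can be obtained from an element of ${\rm SO}(\Lambda)$. We may therefore choose $W$ with $W\cap\NS(X)=0$.

If the Picard number is $20$, then $H^{1,1}(X,\R)$ is defined over $\Q$, and every split class has rank one. By Theorem~\ref{teo-classification}, all Levi leaves are then compact.
\qed

\end{document}
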